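\documentclass[oneside]{amsart}
\usepackage{amssymb,geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\M}{\mathfrak M}

\begin{document}

\title{The extremal process of local currents in the random checkerboard}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Physicists have predicted since the 1980s that the largest local current in
a random conductor obeys a Gumbel law of weakest-link type. We prove this
for the planar two-phase random checkerboard, at every finite contrast and
every volume fraction. The hot spots in a box of side $L$, centered and
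scaled, converge to a Poisson process with exponential intensity. The
largest current has Gumbel fluctuations of relative size $\alpha/(2\log L)$,
where $\alpha$ is the exponent of Machta and Guyer. In dimensions three and
higher we obtain the Poisson and Gumbel limits along a set of sizes of
logarithmic density one. The main step is a ratio limit theorem for the tail
of the current, proved by flipping cells at a distance from the hot spot.
\end{abstract}

\maketitle

\section{Introduction}

The conductivity of the random checkerboard in dimension $d\ge2$ is
\[
a(x)=K^{\omega_z},\qquad x\in Q_z=z+[-\tfrac12,\tfrac12)^d,\quad z\in\Z^d,
\]
where $K>1$ and the $\omega_z$ are independent Bernoulli variables of mean
$p\in(0,1)$. Call $f$ \emph{$a$-harmonic} if $\nabla\cdot a\nabla f=0$. For
$\xi\in\R^d$ there is an $a$-harmonic function $u_\xi$ on $\R^d$, unique up
to a constant, whose gradient is $\Z^d$-stationary and square integrable with
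$\E\int_{Q_0}\nabla u_\xi=\xi$. The function $u=u_{e_1}$ is the potential
under a unit applied field. The current in a cell and its largest value in
$\Lambda_L=\{1,\dots,L\}^d$ are
\[
J_z(f)=\int_{Q_z}a\nabla f,\qquad X_z=|J_z(u)|,\qquad
M_L=\max_{z\in\Lambda_L}X_z .
\]
If a cell burns when its current exceeds $1$, then the first failure in
$\Lambda_L$ occurs at the applied field $1/M_L$.

Duxbury, Beale and Leath \cite{DBL,DLB}, working with fuse networks, argued
that the largest current comes from rare, nearly independent defects. This
leads to the ``modified Gumbel'' law
\begin{equation}\label{eq:DLB}
\P\{M_L\le t\}\approx\exp\big(-cL^d\exp(-kt^{1/\alpha})\big),
\end{equation}
with an exponent $\alpha$ that depends on the worst defect. For planar media
with two conducting phases, Machta and Guyer \cite{MG} proposed that the
worst defect is a funnel, and a continuum computation gives
\begin{equation}\label{eq:alpha}
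\alpha=\frac{1-\gamma}2,\qquad\gamma=\frac4\pi\arctan K^{-1/2}.
\end{equation}
Formula \eqref{eq:DLB} says much more than that $M_L$ has order
$(\log L)^\alpha$. It describes the law of $M_L$ at the relative scale
$1/\log L$, which logarithmic tail estimates do not see. This paper is about
that scale.

Large currents come in clusters, and we keep one site from each. Order the
sites by $X_z$, breaking ties lexicographically. Call $z$ a \emph{hot spot}
if it is the top site of $\{y:|y-z|_\infty\le\log L\}$. Set
\[
\mu_L(t)=\P\{0\text{ is a hot spot},\ X_0>t\},\qquad
m_L=\inf\{t\ge0:L^d\mu_L(t)\le1\}.
\]
For $\lambda>0$, the \emph{extremal process of currents} is
\[
\Xi_L^\lambda=\sum_{z\in\Lambda_L\text{ hot spot}}
\delta_{(z/L,\ \lambda d\log L\,(X_z/m_L-1))}.
\]
We use the vague topology on $[0,1]^d\times(-\infty,\infty]$, and write
$\Xi_\infty$ for the Poisson process with intensity $dx\,e^{-y}dy$.

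\begin{thm}\label{thm:main}
Let $d=2$, $K>1$ and $p\in(0,1)$. With $\alpha$ as in \eqref{eq:alpha},
$\Xi_L^{1/\alpha}$ converges in distribution to $\Xi_\infty$ as
$L\to\infty$. For large $L$, the ratio $m_L/(\log L)^\alpha$ lies between two
positive constants.
\end{thm}

In particular, \eqref{eq:DLB} holds in the following form.

\begin{cor}\label{cor:gumbel}
Let $d=2$. For every $y\in\R$,
\[
\lim_{L\to\infty}\P\Big\{\frac{2\log L}{\alpha}\Big(\frac{M_L}{m_L}-1\Big)
\le y\Big\}=\exp(-e^{-y}).
\]
Equivalently, with $k_L=2m_L^{-1/\alpha}\log L$, which is bounded away from
$0$ and $\infty$,
\[
\lim_{L\to\infty}\ \sup_{t>0}\Big|\P\{M_L\le t\}
-\exp\big(-L^2\exp(-k_Lt^{1/\alpha})\big)\Big|=0 .
\]
\end{cor}

In higher dimensions we do not identify the worst defect. The same limits
nevertheless hold for almost all sizes.

\begin{thm}\label{thm:high}
Let $d\ge3$, $K>1$ and $p\in(0,1)$. There are a set
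$\mathcal L\subset\mathbb N$ of logarithmic density one and numbers
$\lambda_L\in[1/\log\log L,\log\log L]$ such that, as $L\to\infty$ in
$\mathcal L$, the process $\Xi_L^{\lambda_L}$ converges in distribution to
$\Xi_\infty$, and $\lambda_Ld\log L\,(M_L/m_L-1)$ converges to a standard
Gumbel variable.
\end{thm}

\begin{rem*}
We do not prove that $k_L$ converges, or that the exceptional sizes in
Theorem \ref{thm:high} can be removed. Lattice networks and media with an
insulating phase are not treated here.
\end{rem*}

\subsection*{Large currents in related models}

For resistor networks, the size and the law of the largest current have been
studied through defect heuristics and simulations
\cite{DBL,DLB,LD,MG,CMG,SWMF}; see Redner \cite{Re} for a survey. In those
works the form of the tail and the independence of the defects are assumed or
observed numerically. We know of no earlier proof of a limit law for the
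largest current in a random checkerboard, or in an i.i.d.\ resistor network,
in dimension $d\ge2$.

The closest rigorous results come from quantitative homogenization. The
large-scale regularity theory of Armstrong and Smart \cite{AS} and of Gloria,
Neukamm and Otto \cite{GNO}, sharpened in \cite{GO,AKM,AK1,AK2,AKL}, gives
stretched exponential upper bounds on the tail of $X_0$. Hence $M_L$ is at
most a power of $\log L$. On the deterministic side, Piccinini and Spagnolo
\cite{PS} showed that $\gamma$ is the optimal H\"older exponent for planar
equations with a scalar coefficient in $[1,K]$. We use both results.

\subsection*{Method of proof: tails and flips}

Define the logarithmic tail and its inverse by
\[
H(t)=-\log\P\{X_0>t\},\qquad T(h)=\sup\{t\ge0:H(t)\le h\}.
\]
Let $\|g\|_{z,R}$ be the root mean square of $g$ on the ball $B_R(z)$. For
$r\ge d$, the largest amplification available within distance $r$ is
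\[
V(r)=\sup\big\{|J_0(f)|:\ d\le\rho\le r,\ f\text{ is $a$-harmonic in }
B_\rho(0),\ \|\nabla f\|_{0,\rho}\le1\big\},
\]
where the supremum is also over all checkerboards $a$. We first show that a
uniform field can excite the best amplifier.

\begin{prop}\label{prop:order}
For $d\ge2$ and large $h$, $\ cV(h^{1/d})\le T(h)\le CV(h^{1/d})$.
\end{prop}

In the plane we compare nearby levels by stretching a defect radially. An
identity built on the inequality of \cite{PS} determines the effect of the
stretching on the current. A large deviation principle for H-convergence
determines its cost.

\begin{prop}\label{prop:plane}
Let $d=2$. Then $ch^\alpha\le T(h)\le Ch^\alpha$ for large $h$, and
$T(\theta h)/T(h)\to\theta^\alpha$ as $h\to\infty$, for every $\theta>0$.
\end{prop}

Both propositions concern logarithms of probabilities. The next theorem turns
such information into a limit law.

\begin{thm}\label{thm:ratio}
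Let $d\ge2$, $L_n\to\infty$ and $h_n=d\log L_n+o(1)$. Suppose that
\[
g(\delta)=\lim_{n\to\infty}\log\frac{T((1+\delta)h_n)}{T(h_n)}
\]
exists for $\delta$ near $0$ and is differentiable at $0$. Then $g'(0)>0$,
$m_{L_n}/T(h_n)\to1$, and $\Xi_{L_n}^\lambda\to\Xi_\infty$ in distribution
with $\lambda=1/g'(0)$. With probability tending to one, $M_{L_n}$ is
attained at a hot spot.
\end{thm}

A defect of probability $e^{-h}$ has diameter about $h^{1/d}$. Take a ball of
$N\gg h$ cells next to it, in the direction of the field. Even given the
defect, the medium in this ball is typical. We show that raising the
conductivity of a random cell of the ball multiplies the current, on average,
by about $1+c_0/N$, where $c_0$ \emph{does not depend on the defect}. The
effect of such flips on probabilities is an explicit ratio of binomial
weights. Flipping many cells and comparing with the logarithmic tail
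determines this ratio. Flipping fewer cells then shows that the tail is
exponential at the relative scale $1/h$.

Exponential intensities of extremal processes have been derived from small
perturbations of the disorder by Biskup and Louidor \cite{BL} and by Subag
and Zeitouni \cite{SZ}, for Gaussian fields. There the perturbation comes
from an exact invariance in law. Here the binomial weights take its place, as
in Kesten's ratio limit theorem \cite{Ke}. Random flips with a biased effect
were used by Lember and Matzinger \cite{LM} to bound fluctuations from below.

\subsection*{Structure of the paper}

Section \ref{sec:not} fixes notation and lists the results that we quote.
Section \ref{sec:main} deduces the main results from the three statements
above. Propositions \ref{prop:order} and \ref{prop:plane} are proved in
Sections \ref{sec:order} and \ref{sec:plane}, and Theorem \ref{thm:ratio} in
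Section \ref{sec:ratio}. The mean effect of a flip is computed in Section
\ref{sec:infl}. The appendix contains the large deviation lemma.

\section{Notation and standard tools}\label{sec:not}

The constants $c,C>0$ depend on $d,K,p$ and on parameters already fixed. We
write $A\ll B$ if $A/B\to0$, and set $B_R=B_R(0)$ and $D_R=(-R,R)^d$. Since
$\E J_0(u)\ne0$, we have $c\le T(h)<\infty$ for large $h$. By definition,
\begin{equation}\label{eq:TH}
t<T(h)\Rightarrow H(t)\le h,\qquad t>T(h)\Rightarrow H(t)>h ,
\end{equation}
and
\begin{equation}\label{eq:doubling}
V(r)\le V(\theta r)\le\theta^{d/2}V(r),\qquad\theta\ge1 .
\end{equation}

A function has \emph{finite energy} if its gradient is in $L^2(\R^d)$. For a
site $z$ and a unit vector $e$, the \emph{dipole} is the finite energy
function $v$ such that $\int a\nabla v\cdot\nabla\phi=e\cdot J_z(\phi)$ for
all $\phi$ of finite energy. For a vector field $G\in L^2$, let $w_G$ be the
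finite energy solution of
$\int a\nabla w_G\cdot\nabla\phi=\int G\cdot\nabla\phi$. Then
\begin{equation}\label{eq:recip}
e\cdot J_z(w_G)=\int G\cdot\nabla v,\qquad\|\nabla w_G\|_{L^2}\le\|G\|_{L^2}.
\end{equation}
We freely use the Caccioppoli and Meyers inequalities and the div--curl
lemma.

\subsection*{H-convergence}

For a bounded open set $U$, let $\M(U)$ be the set of measurable symmetric
matrix fields with $1\le b\le K$, with the topology of H-convergence. We use
the following classical facts \cite{Al,JKO}. The space $\M(U)$ is compact and
metrizable. H-convergence is local, is implied by $L^1$ convergence, and
makes Dirichlet and Neumann energies converge. Let $b_n\to b$, let
$f_n\rightharpoonup f$ in $H^1$, and let $q_n\rightharpoonup q$ in $L^2$ be
divergence free. If $f_n$ is $b_n$-harmonic, then
$b_n\nabla f_n\rightharpoonup b\nabla f$. In general, on each open subset,
\begin{equation}\label{eq:lsc}
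\liminf\int b_n\nabla f_n\cdot\nabla f_n\ge\int b\nabla f\cdot\nabla f,
\qquad\liminf\int b_n^{-1}q_n\cdot q_n\ge\int b^{-1}q\cdot q .
\end{equation}
Let $\M_0(U)$ be the closure of the scalar $\{1,K\}$-valued fields. It
contains all scalar constants in $[1,K]$. Each of its elements is the limit,
as $r\to\infty$, of $a_r(r\,\cdot)$ for suitable checkerboards $a_r$.

For a cube $\square$ with outer normal $n$, set
\begin{align*}
\mathcal D(b,\square,\xi)&=\min\Big\{\frac1{|\square|}\int_\square
b\nabla f\cdot\nabla f:\ f=\xi\cdot x\text{ on }\partial\square\Big\},\\
\mathcal N(b,\square,\xi)&=\min\Big\{\frac1{|\square|}\int_\square
b^{-1}q\cdot q:\ \nabla\cdot q=0,\ q\cdot n=\xi\cdot n\text{ on }
\partial\square\Big\}.
\end{align*}
Almost surely $a(r\,\cdot)$ H-converges to a constant $\bar a\in(1,K)$, which
is scalar by cubic symmetry. As $\square$ grows,
$\E\mathcal D(a,\square,\xi)\to\bar a|\xi|^2$ and
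$\E\mathcal N(a,\square,\xi)\to|\xi|^2/\bar a$; see
\cite[Chapters 1 and 2]{AKM}.

\subsection*{Large-scale regularity}

\begin{thm}[known]\label{thm:known}
There are $\beta>0$ and a stationary field $r_*(z)\ge d$, with
$\P\{r_*(0)>r\}\le Ce^{-cr^d}$, such that for $r_*(z)\le\rho\le R$ and every
$f$ that is $a$-harmonic in $B_R(z)$,
\begin{align}
\inf_{k\in\R}\|u_\xi-\xi\cdot x-k\|_{z,R}
&\le C|\xi|R\,(r_*(z)/R)^\beta,\label{eq:sub}\\
\|\nabla f\|_{z,\rho}&\le C\|\nabla f\|_{z,R}.\label{eq:lip}
\end{align}
\end{thm}

This holds for all uniformly elliptic $\Z^d$-stationary fields with finite
range of dependence. See \cite[Theorem A]{AK2} and, for the algebraic rate,
\cite[Theorems C and D]{AKL} or \cite{AK1}. (To pass to \eqref{eq:sub} from
the same bound for Dirichlet solutions, compare the radii $R,2R,4R,\dots$
using \eqref{eq:lip}, and sum.)

We record three consequences. First, for $R\ge r_*(z)$ and $f$ as above,
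\begin{equation}\label{eq:JV}
|J_z(f)|\le CV(r_*(z))\|\nabla f\|_{z,R},\qquad
\|\nabla u_\xi\|_{z,R}\le C|\xi|,\qquad X_z\le CV(r_*(z)).
\end{equation}
Second, sublinear $a$-harmonic functions are constant. So if $a'$ is obtained
from $a$ by changing finitely many cells and $u'$ is its potential, then
$u'-u$ has finite energy and
\begin{equation}\label{eq:change}
u'-u=w_G,\qquad G=(a-a')\nabla u' .
\end{equation}
Third, let $u^R$ be $a$-harmonic in $z+D_R$ with boundary values $x_1$, and
set $X_z^R=|J_z(u^R)|$. Up to a constant, $u-u^R$ minimizes the energy among
functions with the boundary values of $u-x_1-k$. Cut off the latter function
in a boundary layer of width $\tau R$. By Meyers' inequality and
\eqref{eq:sub}, the mean energy of $u-u^R$ is at most
$C\tau^c+C\tau^{-2}(r_*(z)/R)^{2\beta}$. Optimizing in $\tau$ and decreasing
$\beta$, we obtain
\begin{equation}\label{eq:local}
|X_z-X_z^R|\le CV(r_*(z))\,(r_*(z)/R)^\beta,\qquad R\ge r_*(z).
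\end{equation}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:high} and Corollary
\ref{cor:gumbel}, assuming Propositions \ref{prop:order} and
\ref{prop:plane} and Theorem \ref{thm:ratio}}\label{sec:main}

Let $d=2$. By Proposition \ref{prop:plane}, the hypothesis of Theorem
\ref{thm:ratio} holds along all $L$, with $g(\delta)=\alpha\log(1+\delta)$.
This proves Theorem \ref{thm:main} and the first part of Corollary
\ref{cor:gumbel}. At $t=m_L(1+\alpha y/(2\log L))$ we have
$k_Lt^{1/\alpha}=2\log L+y+o(1)$. Thus the two monotone functions in the
second part both converge to $\exp(-e^{-y})$. The convergence is uniform
because the limit is a continuous distribution function.

Let $d\ge3$ and take any sequence $k_n\to\infty$. By Proposition
\ref{prop:order} and \eqref{eq:doubling}, the nondecreasing functions
$s\mapsto\log(T(dk_ns)/T(dk_n))$ are uniformly bounded on $[1,2]$. By Helly's
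theorem they converge pointwise along a subsequence, and the limit is
differentiable at almost every $s$. For such $s\in(1,2)$, Theorem
\ref{thm:ratio} applies with $h_n=dk_ns$ and $L_n=\lfloor e^{k_ns}\rfloor$.

Fix a bounded metric for convergence in distribution. Let $\Delta(L)$ be the
infimum, over $\lambda\in[1/\log\log L,\log\log L]$, of the distance between
$(\Xi_L^\lambda,\lambda d\log L\,(M_L/m_L-1))$ and the pair formed by
$\Xi_\infty$ and the height of its top atom. Along the subsequence,
$\Delta(\lfloor e^{k_ns}\rfloor)\to0$ for almost every $s$. Since $(k_n)$ was
arbitrary, dominated convergence gives
\[
\lim_{k\to\infty}\frac1k\int_k^{2k}\Delta(\lfloor e^s\rfloor)\,ds=0 .
\]
Hence $\sum_{l\le L}\Delta(l)/l=o(\log L)$, and $\Delta\to0$ along a set of
logarithmic density one.\qed

\section{Proof of Proposition \ref{prop:order}}\label{sec:order}

The upper bound follows from $X_0\le CV(r_*(0))$ and \eqref{eq:doubling}. For
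the lower bound it suffices to find $A$ such that $V(r)\le AT(Ar^d)$ for all
$r\ge d$. Suppose instead that $V_n:=V(\tilde r_n)>nT(n\tilde r_n^d)$ for
some $\tilde r_n$. Choose a radius $r=r_n\le\tilde r_n$, a checkerboard
$a_n^0$, an $a_n^0$-harmonic function $f_n$ in $B_r$ and a unit vector
$e=e(n)$ such that
\[
\|\nabla f_n\|_{0,r}\le1,\qquad e\cdot J_0(f_n)\ge V_n/2 .
\]
Then $cn\le V_n\le Cr^{d/2}$, and $H(V_n/n)>nr^d$ by \eqref{eq:TH}.

\emph{Step 1: two families of media.} Let $a_n$ equal $a_n^0$ on the cells
meeting $B_{r/2}$ and equal the random field $a$ elsewhere. Let $B'$ be a
rational ball with closure outside $\overline B_1$, and let
$\tau\in(0,K-\bar a)$ be rational. Define $a_n'$ by also overwriting the
cells meeting $rB'$ with a deterministic pattern whose rescaling H-converges
to $\bar a+\tau$.

Each of these fields has the law of $a$ conditioned on an event of
probability at least $e^{-Cr^d}$, where $C$ depends on $B'$. By the
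Borel--Cantelli lemma, almost surely, for all $(B',\tau)$ and large $n$, both
media satisfy
\begin{equation}\label{eq:small}
X_0\le V_n/n,\qquad r_*(0)\le Cr .
\end{equation}
Fix such a sample, for which also $a(r\,\cdot)\to\bar a$.

Pass to a subsequence along which $a_n^0(r\,\cdot)\to b^0$ in $B_1$ and,
modulo constants, $f_n(r\,\cdot)/r\rightharpoonup F$ in $H^1(B_1)$. The
function $F$ is $b^0$-harmonic. Moreover $a_n(r\,\cdot)\to b$ and
$a_n'(r\,\cdot)\to b'=b+\tau1_{B'}$, where $b=b^0$ in $B_{1/2}$ and
$b=\bar a$ elsewhere.

Let $u_n,u_n'$ be the two potentials. By \eqref{eq:small} and \eqref{eq:sub},
their rescalings have subsequential limits $U,U'$, which are $b$-harmonic and
$b'$-harmonic and differ sublinearly from $x_1$. Outside a ball, $U-x_1$ and
$U'-x_1$ are harmonic with zero flux. Hence they have finite energy, and
$\nabla U\to e_1$ at infinity. The energy estimate gives
\begin{equation}\label{eq:UU}
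\|\nabla U'-\nabla U\|_{L^2}\le\tau\|\nabla U\|_{L^2(B')} .
\end{equation}

\emph{Step 2: the dipole is visible from outside.} Let $v_n$ be the dipole of
$a_n$ for $(0,e)$. If $G$ vanishes on $B_{r/4}$, then
$|J_0(w_G)|\le CV_nr^{-d/2}\|G\|_{L^2}$, by the definition of $V$. By
\eqref{eq:recip}, the gradients of $r^{d-1}v_n(r\,\cdot)/V_n$ are bounded in
$L^2(\R^d\setminus B_{1/4})$. Along a subsequence and modulo constants, these
functions converge weakly to a function $\bar v$ that is $b$-harmonic outside
$\overline B_{1/4}$.

Let $\chi\in C_c^\infty(B_{1/2})$ equal $1$ near $\overline B_{1/4}$. Test
the equation of $v_n$ with $\chi(\cdot/r)f_n$, test that of $f_n$ with
$\chi(\cdot/r)v_n$, and subtract. In the limit,
\begin{equation}\label{eq:pair}
\int b^0(F\nabla\bar v-\bar v\nabla F)\cdot\nabla\chi
=\lim\frac{e\cdot J_0(f_n)}{V_n}\ge\frac12 .
\end{equation}
Suppose that $\bar v$ is constant outside $B_{1/2}$. Then it is
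$b^0$-harmonic in $B_1\setminus\overline B_{1/4}$, so the vector field in
\eqref{eq:pair} is divergence free there. We may then replace $\chi$ by a
cutoff in $C_c^\infty(B_1)$ equal to $1$ near $\overline B_{1/2}$. The
integral becomes a multiple of $\int b^0\nabla F\cdot\nabla\chi=0$, which
contradicts \eqref{eq:pair}.

Thus, outside $\overline B_{1/2}$, $\bar v$ is a nonconstant harmonic
function of finite energy. Its leading nonconstant term $P$ at infinity is
homogeneous of negative degree, so $\partial_1P\not\equiv0$. Since
$\nabla U\to e_1$, we can choose $B'$ so that
$\int_{B'}\nabla U\cdot\nabla\bar v\ne0$.

\emph{Step 3: exciting the dipole.} By \eqref{eq:recip} and
\eqref{eq:change},
\[
e\cdot J_0(u_n'-u_n)=\int\chi_1(\cdot/r)
\big(a_n\nabla v_n\cdot\nabla u_n'-a_n'\nabla u_n'\cdot\nabla v_n\big),
\]
where $\chi_1\in C_c^\infty(\R^d\setminus\overline B_1)$ equals $1$ near
$\overline{B'}$. Divide by $V_n$. The left side tends to $0$ by
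\eqref{eq:small}. By the div--curl lemma the right side tends to
$-\tau\int_{B'}\nabla U'\cdot\nabla\bar v$. By \eqref{eq:UU} this is nonzero
for small $\tau$, a contradiction.\qed

\section{Proof of Proposition \ref{prop:plane}}\label{sec:plane}

In this section $d=2$. In the first two subsections, $a$ may be any
measurable scalar function with values in $[1,K]$.

\subsection{The best amplification}

Write $x=e^s(\cos\theta,\sin\theta)$. These coordinates are conformal. On
each circle let $\tilde f$ be $f$ minus its mean with weight $a\,d\theta$,
and set
\[
\mathcal Q_s(f,g)=\int a(f_\theta g_\theta-\gamma^2\tilde f\tilde g)\,d\theta .
\]
The weighted Wirtinger inequality of Piccinini and Spagnolo \cite{PS} (see
also \cite{Ri}) states that $\mathcal Q_s(f,f)\ge0$ for every periodic
$f\in H^1$.

We recall their monotonicity argument. Let $f$ be $a$-harmonic in $B_R$ and
let $E(s)=\int_{|x|<e^s}a|\nabla f|^2$. For almost every $s$ we have
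$\int af_s\,d\theta=0$ and $E(s)=\int a\tilde ff_s\,d\theta$. Therefore
\begin{equation}\label{eq:mono}
E'-2\gamma E=\int a(f_s-\gamma\tilde f)^2d\theta+\mathcal Q_s(f,f)\ge0 .
\end{equation}
So $e^{-2\gamma s}E(s)$ is nondecreasing. Since $Q_0\subset B_1$,
\begin{equation}\label{eq:PS}
|J_0(f)|\le CR^{1-\gamma}\|\nabla f\|_{0,R},\qquad R\ge1 .
\end{equation}

The funnel attains this bound. Take four quadrants meeting at a corner of
$Q_0$, with alternating conductivities and with $a=K$ on $Q_0$. Use polar
coordinates $(\varrho,\theta)$ at that corner, measured from the bisector of
the quadrant of $Q_0$. Let $\phi(\theta)=\cos\gamma\theta$ on
$[-\frac\pi4,\frac\pi4]$, let
$\phi(\theta)=\sqrt K\sin\gamma(\frac\pi2-\theta)$ on
$[\frac\pi4,\frac{3\pi}4]$, and let $\phi(\theta+\pi)=-\phi(\theta)$. Since
$\tan(\gamma\pi/4)=K^{-1/2}$, the function $f=\varrho^\gamma\phi(\theta)$ is
$a$-harmonic. It has $J_0(f)\neq0$ and
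$\|\nabla f\|_{0,R}\le CR^{\gamma-1}$.

Thus $V(r)$ has order $r^{1-\gamma}$. By Proposition \ref{prop:order}, $T(h)$
has order $h^\alpha$, and for large $t$,
\begin{equation}\label{eq:Horder}
ct^{1/\alpha}\le H(t)\le C_0t^{1/\alpha}.
\end{equation}

\subsection{Stretching a defect}

Let $\mathcal J(a,R)$ be the value of $J_0$ on the $a$-harmonic function in
$D_R$ with boundary values $x_1$.

\begin{lem}\label{lem:stretch}
Let $R_1\ge1$, $S\ge2$, $R\ge e^SR_1$ and $|\delta|\le1$. Let $\Phi$ be the
radial map that is the identity on $B_{R_1}$, is $x\mapsto e^\delta x$
outside $B_{e^SR_1}$, and is affine in the coordinate $s$ in between. Then
\[
\big|\mathcal J(a\circ\Phi^{-1},e^\delta R)
-e^{(1-\gamma)\delta}\mathcal J(a,R)\big|\le CR^{1-\gamma}/S ,
\]
where $C$ depends only on $K$.
\end{lem}

\begin{proof}
Fix a unit vector $e$. In the medium $a_\delta=a\circ\Phi^{-1}$ on
$D_{e^\delta R}$, let $f$ be harmonic with boundary values $e^{-\delta}x_1$,
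and let $v$ be the dipole for $(0,e)$ with zero boundary values. Put
$j(\delta)=e\cdot J_0(f)$. Below, tildes and $\mathcal Q_s$ refer to
$a_\delta$.

Pull the problem back by $\Phi$. The domain and the boundary values no longer
depend on $\delta$. The coefficient changes only in the annulus, where in the
coordinates $(s,\theta)$ it is $a\,\mathrm{diag}(k^{-1},k)$ with
$k=1+\delta/S$. Differentiate the equation in $\delta$, test with the dipole,
and return to the stretched coordinates. This gives
\begin{equation}\label{eq:jprime}
j'(\delta)=\frac1{|I|}\int_I\int a_\delta(f_sv_s-f_\theta v_\theta)
\,d\theta\,ds,\qquad I=[\log R_1,\log R_1+S+\delta].
\end{equation}

For almost every $s\in(0,\log e^\delta R)$, both $f$ and $v$ have zero flux
through the circle of radius $e^s$, and Green's identity reads
$j=\int a_\delta(\tilde vf_s-\tilde fv_s)\,d\theta$. Hence
\begin{equation}\label{eq:identity}
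\int a_\delta(f_sv_s-f_\theta v_\theta)\,d\theta+\gamma j
=\int a_\delta(f_s-\gamma\tilde f)(v_s+\gamma\tilde v)\,d\theta
-\mathcal Q_s(f,v).
\end{equation}
Let $E_*(s)=\int_{|x|>e^s}a_\delta|\nabla v|^2
=-\int a_\delta\tilde vv_s\,d\theta$. As in \eqref{eq:mono},
\[
-E_*'-2\gamma E_*=\int a_\delta(v_s+\gamma\tilde v)^2d\theta
+\mathcal Q_s(v,v)\ge0 .
\]
By the Cauchy--Schwarz inequality, the square of \eqref{eq:identity} is at
most $(e^{-2\gamma s}E)'\cdot(-e^{2\gamma s}E_*)'$. The integral over $I$ of
the first factor is at most $CR^{2-2\gamma}$, because the energy of $f$ is at
most $CR^2$. The integral of the second is at most $E_*(0)\le C$. By
\eqref{eq:jprime}, $|j'+\gamma j|\le CR^{1-\gamma}/S$. Integrate in $\delta$,
and note that
$e\cdot\mathcal J(a_\delta,e^\delta R)=e^\delta j(\delta)$.
\end{proof}

\subsection{Comparison of two levels}

The following lemma is proved in the appendix.

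\begin{lem}\label{lem:LD}
Let $U\subset\R^2$ be bounded and open, and let $b\in\M(U)$. With $O$ ranging
over the neighborhoods of $b$,
\[
\sup_O\liminf_{r\to\infty}\frac{-\log\P\{a(r\,\cdot)\in O\}}{r^2}
=\sup_O\limsup_{r\to\infty}\frac{-\log\P\{a(r\,\cdot)\in O\}}{r^2}=:I_U(b).
\]
\end{lem}

For $b\in\M_0(U)$ the value $I_U(b)$ is finite, as one sees by prescribing
all the cells. Fix $|\delta|\le1$ and a small $\eps>0$, and put
$r=t^{1/(1-\gamma)}$, so that $r^2=t^{1/\alpha}$. We claim that for large
$t$,
\begin{equation}\label{eq:compare}
H\big((e^{(1-\gamma)\delta}-7\eps)t\big)\le e^{2\delta}H(t)+4\eps r^2 .
\end{equation}
With \eqref{eq:Horder}, this gives
$\limsup H(\theta t)/H(t)\le\theta^{1/\alpha}$ for all $\theta$ near $1$. The
same bound for $1/\theta$ gives the matching lower limit. So $H$ is regularly
varying with index $1/\alpha$, and its inverse $T$ with index $\alpha$. It
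remains to prove \eqref{eq:compare}.

\emph{Step 1: parameters.} By \eqref{eq:local} we can fix $M\ge3$ such that,
for $R=Mr$ and for $R=e^\delta Mr$,
\begin{equation}\label{eq:locplane}
\P\{|X_0-X_0^R|>\eps t\}\le e^{-(10C_0+10)r^2}.
\end{equation}
Fix $S$ so that the error in Lemma \ref{lem:stretch}, with $R=Mr$, is at most
$\eps t$. Fix $\eta\in(0,\frac14)$ so small that every pattern on the cells
meeting $B_{3\eta r}$ has probability at least $e^{-\eps r^2}$. Let
$\eta'=\eta e^{-S}/2$ and take $R_1=2\eta'r$. Set
\[
\Omega=D_{e^\delta M}\setminus\overline B_{\eta'},\qquad
\Omega'=D_{e^\delta M}\setminus\overline B_{3\eta},\qquad
\tilde a=(a\circ\Phi^{-1})(r\,\cdot).
\]
Then $\tilde a=a(r\,\cdot)$ on $B_{2\eta'}$ and
$\tilde a=a(e^{-\delta}r\,\cdot)$ on $\Omega'$.

Fix a metric on $\M(\Omega)$. Consider scalar fields $b_1,b_2$ on
$D_{e^\delta M}$ that agree on $B_{\eta'}$ and are within distance $\zeta$ on
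$\Omega$. By compactness and locality, the $L^2$ distance between their
Dirichlet solutions with data $x_1$ tends to $0$ with $\zeta$, uniformly. The
difference of the solutions is $b_1$-harmonic in $B_{\eta'}$. By
Caccioppoli's inequality and \eqref{eq:PS}, we can fix $\zeta>0$ such that
for all such pairs and all large $r$,
\begin{equation}\label{eq:equi}
|\mathcal J(b_1(\cdot/r),e^\delta Mr)-\mathcal J(b_2(\cdot/r),e^\delta Mr)|
\le\eps t .
\end{equation}

\emph{Step 2: a likely stretched defect.} Write $I=I_{\Omega'}$. By Lemma
\ref{lem:LD}, each $b\in\M_0(\Omega)$ has a neighborhood $O_b$, of radius at
most $\zeta/2$, such that for large $r$,
\[
\P\{\tilde a\in O_b\}\le\exp\big(-e^{-2\delta}r^2(I(b)-\eps)\big).
\]
Fix a finite subcover of $\M_0(\Omega)$. By \eqref{eq:locplane}, the event
$\{X_0^{Mr}>(1-\eps)t\}$ has probability at least $e^{-H(t)}/2$. So for some
$b$ from the finite family, its intersection with $\{\tilde a\in O_b\}$ has
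probability at least $ce^{-H(t)}$. Hence
\begin{equation}\label{eq:cost}
r^2I(b)\le e^{2\delta}H(t)+\eps r^2+C .
\end{equation}
Fix a configuration $\omega^*$ in this intersection.

\emph{Step 3: realizing it by checkerboards.} Let $O'$ be a neighborhood of
$b$ in $\M(\Omega')$. Take any configuration with $a(r\,\cdot)\in O'$.
Overwrite the cells meeting $B_{\eta'r}$ with $\omega^*$. Overwrite the other
cells meeting $B_{3\eta r}$ with a deterministic pattern whose rescaling
H-converges to $b$. By compactness and locality, if $O'$ is small and $r$ is
large, the rescaled result is within $\zeta/2$ of $b$ on $\Omega$. Here $O'$
depends only on $b$. By Lemma \ref{lem:LD}, the configurations so obtained
have total probability at least $\exp(-r^2(I(b)+2\eps))$.

Each of them, after rescaling, agrees with $\tilde a(\omega^*)$ on
$B_{\eta'}$ and is within $\zeta$ of it on $\Omega$. By Lemma
\ref{lem:stretch} and \eqref{eq:equi}, it satisfies
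\[
X_0^{e^\delta Mr}\ge e^{(1-\gamma)\delta}(1-\eps)t-2\eps t .
\]
By \eqref{eq:cost} and \eqref{eq:Horder}, the probability in
\eqref{eq:locplane} is negligible compared with
$\exp(-r^2(I(b)+2\eps))$. This proves \eqref{eq:compare}.\qed

\section{Auxiliary results and the proof of Theorem
\ref{thm:ratio}}\label{sec:ratio}

Let $\mathcal B=\Z^d\cap B_r(3re_1)$ and $N=|\mathcal B|$. Write
$J_z=J_z(u)$, and let $\Delta_yJ_z$ be the change in $J_z$ when $\omega_y$ is
flipped. The first lemma, proved in Section \ref{sec:infl}, gives the mean
and the size of these changes.

\begin{lem}\label{lem:infl}
There are $c_0>0$, $\nu\in(1,2]$ and $C$ with the following property. For
each $\eps>0$ there is $\kappa>0$ such that, for large $r$ and outside an
event of probability at most $e^{-\kappa r^d}$, every $z$ with
$|z|+r_*(z)\le\kappa r$ satisfies
\begin{gather}
\Big|\sum_{y\in\mathcal B:\,\omega_y=0}\Delta_yJ_z-(1-p)c_0J_z\Big|
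+\Big|\sum_{y\in\mathcal B:\,\omega_y=1}\Delta_yJ_z+pc_0J_z\Big|
\le\eps V(r_*(z)),\label{eq:mean}\\
\sum_{y\in\mathcal B}|\Delta_yJ_z|^\nu\le CN^{1-\nu}V(r_*(z))^\nu.
\label{eq:moment}
\end{gather}
\end{lem}

The second lemma compares tail probabilities. Given also $h$ and $\rho$, set
\[
Y=\max_{|z|_\infty\le\rho}X_z,\qquad F(t)=\P\{Y>t\},\qquad
S=\sum_{y\in\mathcal B}\omega_y,\qquad\Theta=\frac{S-pN}{c_0p(1-p)h},
\]
and $\mathcal E_t=\{Y>t,\ |S-pN|\le2\sqrt{Nh}\}$. By Hoeffding's inequality,
$\P(\mathcal E_t)\ge F(t)-2e^{-8h}$.

\begin{lem}\label{lem:flip}
Let $h\to\infty$, and let $t,r,\rho,x$ vary with $h$ so that
\[
t\ge T(h)/2,\quad h\ll r^d\le h^2,\quad0\le\rho\ll r,\quad
N|x|\to\infty,\quad Nx^2\le h .
\]
Then for each $\eps\in(0,1)$, eventually,
\[
F(te^{x-\eps|x|})\ge(1-\eps)\,
\E\big[\exp(-h\Theta x-\eps h|\Theta x|-CNx^2);\,\mathcal E_t\big]-e^{-3h}.
\]
\end{lem}

\subsection{Proof of Theorem \ref{thm:ratio}, assuming Lemma \ref{lem:flip}}

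We drop the index $n$ and put $t=T(h)$ and $\mu=\mu_L$.

\emph{Step 1: the slope.} Since $g$ is nondecreasing, $g'(0)\ge0$. Suppose
that $g'(0)=0$. A diagonal argument gives $\delta\to0$ and
$h^{-1/2}\le x\ll\delta$ with $T((1+\delta)h)<te^{x/4}$. Apply Lemma
\ref{lem:flip} at the level $te^{-x/4}$, with $\rho=0$, $r^d=h\delta/x$ and
$\eps=\frac12$. At this level $F\ge e^{-h}$. The exponent in the lemma is
$O(x\sqrt{Nh}+Nx^2)=o(\delta h)$. So $H(te^{x/4})\le h+o(\delta h)$, which
contradicts \eqref{eq:TH}.

Thus $\lambda=1/g'(0)\in(0,\infty)$. By \eqref{eq:TH},
\[
\limsup_n|H(te^x)/h-1-\lambda x|=o(|x|)\qquad\text{as }x\to0,\ x\ne0.
\]
In particular $H(t')\sim h$ whenever $t'\sim t$. A diagonal argument over
rational $k\neq0$, together with the monotonicity of $H$, gives
$\delta=\delta_n\to0$ with $\delta\ge h^{-1/2}$ such that
\begin{equation}\label{eq:meso}
H(te^{(k+o(1))\delta})=h+(\lambda k+o(1))\delta h
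\qquad\text{for every }k\in\R .
\end{equation}
Let $r^d=h\delta^{-1/2}$ and choose $h^{1/d}\ll\rho_0\ll\rho\ll r$. Note that
$r\ll\log L$ and $\log h\ll\delta h$.

\emph{Step 2: clusters.} By \eqref{eq:local} and Proposition
\ref{prop:order}, for $R\gg h^{1/d}$,
\begin{equation}\label{eq:loc3}
\P\{|X_z-X_z^R|>Ct(h^{1/d}/R)^\beta\}\le e^{-3h}.
\end{equation}
Take $R=\rho_0/3$. If $|y-z|_\infty>\rho_0$, then $X_y^R$ and $X_z^R$ are
independent. So for $t'\sim t$, uniformly over such pairs,
\begin{equation}\label{eq:pairs}
\P\{X_y>t',\ X_z>t'\}\le e^{-(2-o(1))h}.
\end{equation}

Let $\square$ be a lattice cube of side $l\le\sqrt L$. The expected number of
pairs as in \eqref{eq:pairs} within distance $2\log L$ of $\square$ is at
most $\mathsf e=(l+4\log L)^{2d}e^{-(2-o(1))h}$. If there is no such pair and
$\max_\square X>t'$, then the top site of the enlarged cube is a hot spot
within distance $\rho_0$ of $\square$. Also, any two hot spots above $t'$
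form such a pair. Therefore
\[
l^d\mu(t')-\mathsf e\le\P\{\max_\square X>t'\}
\le(l+2\rho_0)^d\mu(t')+\mathsf e .
\]
The case $l=1$, and the bound $\mu\le e^{-H}$, give
$-\log\mu(t')=H(t')+O(\log h)$. It follows that
\begin{equation}\label{eq:cube}
\P\{\max_\square X>t'\}\sim l^d\mu(t'),\qquad\rho_0\ll l\le\sqrt L .
\end{equation}
By \eqref{eq:meso}, $L^d\mu(te^{k\delta})$ tends to $0$ for $k>0$ and to
$\infty$ for $k<0$. Hence $\log(m_L/t)=o(\delta)$.

\emph{Step 3: many flips.} Let $\log(t'/t)=o(\delta)$. By \eqref{eq:meso} and
\eqref{eq:cube},
\begin{equation}\label{eq:Fmeso}
F(t'e^{k\delta})=F(t')\exp(-(\lambda k+o(1))\delta h),\qquad
F(t')=e^{-(1+o(1))h}.
\end{equation}
We claim that $\Theta\to\lambda$ in probability, conditionally on
$\mathcal E_{t'}$. Lemma \ref{lem:flip} applies with $x=\pm\delta$, and
$N\delta^2\ll\delta h$. Fix $\eta\in(0,\lambda)$.

Suppose that the conditional probability of $\{\Theta\le\lambda-\eta\}$ is
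bounded below along a subsequence. The lemma with $x=\delta$, and
\eqref{eq:Fmeso}, give $(1-\eps)\lambda\le(1+\eps)(\lambda-\eta)$. If the same
happens for $\{\Theta\ge\lambda+\eta\}$, then $x=-\delta$ gives
$(1+\eps)\lambda\ge(1-\eps)(\lambda+\eta)$. Both inequalities fail for small
$\eps$, which proves the claim.

\emph{Step 4: few flips.} Apply Lemma \ref{lem:flip} with $x=y/h$, where
$y\ne0$ is fixed. Here $N|x|\to\infty$ and $Nx^2\to0$. By Step 3,
\[
\liminf F(t'e^{(y-\eps|y|)/h})/F(t')\ge(1-\eps)e^{-\lambda y-\eps\lambda|y|}.
\]
Since $y$ and $\eps$ are arbitrary,
$\liminf F(t'e^{y/h})/F(t')\ge e^{-\lambda y}$ for all $y$. The same bound
with $(t'e^{y/h},-y)$ in place of $(t',y)$ shows that the ratio converges to
$e^{-\lambda y}$. By \eqref{eq:cube} this also holds with $\mu$ in place of
$F$. Now $L^d\mu(m_L)\le1<L^d\mu(m_Le^{-\eps/h})$ for every $\eps>0$, so
\begin{equation}\label{eq:intensity}
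L^d\mu(m_Le^{y/h})\to e^{-\lambda y},\qquad y\in\R .
\end{equation}
By monotonicity, $e^{y/h}$ may be replaced by $1+(y+o(1))/h$.

\emph{Step 5: the Poisson limit.} Cover all but $o(L^d)$ sites of $\Lambda_L$
by blocks of side $\lfloor\sqrt L\rfloor$, contained in $\Lambda_L$ and at
mutual distance at least $3L^{1/4}$. Fix a level $t'=m_L(1+y_0/h)$ and
consider the sites within distance $2\log L$ of $\Lambda_L$. With probability
tending to one, two things hold. No hot spot above $t'$ lies outside the
blocks, by \eqref{eq:intensity}. No two sites above $t'$ are at a distance in
$(\rho_0,2\sqrt L]$, by \eqref{eq:pairs}.

On this event every site of $\Lambda_L$ above $t'$ is within $\rho_0$ of a
hot spot that is at least as high and lies in a block. So the hot spots of
$\Lambda_L$ above $t'$ are exactly the top sites of the blocks whose maximum
exceeds $t'$. If $M_L>t'$, it is attained at one of them.

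By \eqref{eq:loc3} with $R=L^{1/4}$, replacing $X$ by $X^R$ changes all block
maxima by $o(m_L/h)$, outside an event of probability $O(e^{-2h})$. The new
block maxima are i.i.d. By \eqref{eq:cube} and \eqref{eq:intensity}, each
exceeds $m_L(1+y/(\lambda h))$ with probability $(1+o(1))L^{-d/2}e^{-y}$. The
Poisson limit theorem for triangular arrays completes the proof.\qed

\subsection{Proof of Lemma \ref{lem:flip} (assuming Lemma \ref{lem:infl})}

Let $j$ be an integer nearest to $Nx/c_0$. Then $|j|\to\infty$,
$|j|=O(\sqrt{Nh})$ and $x\to0$. Write $\pi(s)=\P\{S=s\}$, and fix $s$ with
$|s-pN|\le2\sqrt{Nh}$. The estimates below are uniform in $s$. By Stirling's
formula there is a constant $A$ such that $\pi\ge e^{-Ah}$ between $s$ and
$s+j$.

Let $\mathcal T$ be the event that $r_*(z)^d\le A'h$ for all
$|z|_\infty\le\rho$, and that the conclusion of Lemma \ref{lem:infl} holds
with a small $\eps'$. For a large constant $A'$, eventually
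$\P(\mathcal T^c)\le e^{-(A+5)h}$, because $r^d\gg h$. On $\mathcal T$,
Proposition \ref{prop:order} and \eqref{eq:JV} give $V(r_*(z))+X_z\le Ct$ for
these $z$, with $C$ independent of $\eps'$.

Sample $\omega(0)$ from $\P(\cdot\mid S=s)$ and make $|j|$ steps. At each step
flip a uniformly chosen zero in $\mathcal B$ if $j>0$, and a uniformly chosen
one if $j<0$. By exchangeability, $\omega(i)$ has the law
$\P(\cdot\mid S=s\pm i)$. So the chain visits $\mathcal T^c$ with probability
at most $(|j|+1)e^{-5h}\le e^{-3h}$.

Condition on a starting point in $\mathcal T$ with $Y>t$, and fix $z$ with
$|z|_\infty\le\rho$ and $X_z>t$. Let $J(i)$ be the value of $J_z$ at step
$i$, stopped when the chain leaves $\mathcal T$. The number of sites available
at each step is $(1-p+o(1))N$ if $j>0$, and $(p+o(1))N$ if $j<0$. By
\eqref{eq:mean} and \eqref{eq:moment}, before stopping, the increment of $J$
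has conditional mean
\[
\operatorname{sgn}(j)\,c_0J(i)/N+O(\eps't/N)
\]
and conditional $\nu$-th moment $O((t/N)^\nu)$. By the inequalities of Doob
and von Bahr--Esseen, the maximum of the martingale part has $L^\nu$ norm
$O(|j|^{1/\nu}t/N)=o(|x|t)$.

Hence, with conditional probability $1-o(1)$, we have $J(i)=J(0)+O(|x|t)$ for
all $i$. Inserting this into the conditional means gives, unless the chain
was stopped,
\[
J(|j|)=(1+x)J(0)+O(\eps'|x|t).
\]
For small $\eps'$ this vector has norm greater than $te^{x-\eps|x|}$. Thus
\[
\P\{Y>te^{x-\eps|x|}\mid S=s+j\}\ge(1-\eps)\P\{Y>t\mid S=s\}-e^{-3h}.
\]
Multiply by $\pi(s+j)$ and sum over $s$. Since
$\pi(s+1)/\pi(s)=\frac{p(N-s)}{(1-p)(s+1)}$, we have
\[
\log\frac{\pi(s+j)}{\pi(s)}=-(1+o(1))\frac{j(s-pN)}{p(1-p)N}+O(j^2/N).
\]
On $\{S=s\}$ this equals $-(1+o(1))h\Theta x+O(Nx^2)$, and the lemma
follows.\qed

\section{Proof of Lemma \ref{lem:infl}}\label{sec:infl}

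Let $w^y$ be the change in $u$ when $\omega_y$ is flipped, and let
$\delta_y=\pm(K-1)$ be the change in $a$ on $Q_y$. By \eqref{eq:change},
\begin{equation}\label{eq:gy}
w^y=w_{g_y},\qquad g_y=-\delta_y(\nabla u+\nabla w^y)1_{Q_y},\qquad
\Delta_yJ_z=J_z(w^y)\quad(y\ne z).
\end{equation}
In the flipped medium, $w^y$ is the finite energy solution with the source
$-\delta_y1_{Q_y}\nabla u$. Hence $g_y=\mathsf T_y(\nabla u|_{Q_y})$, where
$\mathsf T_y$ is a linear operator on $L^2(Q_y;\R^d)$ of norm at most $C$.

The operator $\mathsf T_y$ is a norm-continuous function of
$\omega\in\{0,1\}^{\Z^d}$. Indeed, suppose that two media agree on $B_m(y)$,
and solve in both with the same source of unit norm in $Q_y$. The energy of
the difference is at most $C$ times the energy of the first solution outside
$B_m(y)$. By hole filling, this is at most $Cm^{-c}$.

\subsection{Proof of \eqref{eq:moment}}

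Let $|z|+r_*(z)\le r/4$ and let $v$ be a dipole at $z$. If $G$ is supported
in $B_{2r}(3re_1)$, then $w_G$ is $a$-harmonic in $B_{r/2}(z)$. So
\eqref{eq:recip} and \eqref{eq:JV} give
\[
\|\nabla v\|_{3re_1,2r}\le CV(r_*(z))r^{-d},\qquad
\|\nabla u\|_{3re_1,2r}\le C .
\]
Both $u$ and $v$ are $a$-harmonic in this ball. By Meyers' inequality, the
same bounds hold for the $L^{2\nu}$ averages on $B_{3r/2}(3re_1)$, for some
$\nu\in(1,2]$. Finally,
\[
|e\cdot\Delta_yJ_z|=\Big|\int g_y\cdot\nabla v\Big|
\le C\|\nabla u\|_{L^2(Q_y)}\|\nabla v\|_{L^2(Q_y)} .
\]
H\"older's inequality gives \eqref{eq:moment}.

\subsection{Typical sequences}

Call a deterministic sequence of triples $(r,\omega,z)$, with $r\to\infty$,
\emph{typical} if $|z|+r_*(z)\ll r$ and
\begin{equation}\label{eq:typ}
(\ell/r)^d\sum_{y\in\ell\Z^d\cap rU}\psi(\omega_{y+\cdot})\to|U|\,\E\psi
\end{equation}
for every $\ell\in\mathbb N$, every rational box $U$ and every indicator
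$\psi$ of a cylinder event. Then \eqref{eq:typ} holds for all continuous
$\psi$ and all bounded $U$ with null boundary.

Enumerate these countably many conditions. By the bounded differences
inequality, there is $\kappa_k\in(0,1/k)$ such that, for large $r$, the first
$k$ of them hold within $1/k$ outside an event of probability
$e^{-\kappa_kr^d}$. So if the statement about \eqref{eq:mean} were false, then
\eqref{eq:mean} would fail, with a fixed $\eps$, along some typical sequence.
It thus suffices to show that along every typical sequence the left side of
\eqref{eq:mean} is $o(V(r_*(z)))$. Fix such a sequence. In what follows,
weak limits of fields are taken after composing with $x\mapsto rx$.

By \eqref{eq:sub} and \eqref{eq:JV}, $\nabla u_\xi\rightharpoonup\xi$ locally.
Partition $\R^d$ periodically into cubes of side $\ell$ made of cells. Let
$u_{\xi,\ell}$ be $a$-harmonic in each cube and equal to $\xi\cdot x$ on their
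boundaries. Then $\nabla u_{\xi,\ell}\rightharpoonup\xi$. By \eqref{eq:typ},
$a|\nabla u_{\xi,\ell}|^2\rightharpoonup\bar a_\ell|\xi|^2$ as measures, where
$\bar a_\ell\to\bar a$ as $\ell\to\infty$.

By \eqref{eq:lsc}, every H-limit point $b$ of $a(r\,\cdot)$ satisfies
$b\le\bar a$. The same argument with the minimizers of $\mathcal N$ gives
$b^{-1}\le\bar a^{-1}$. So $a(r\,\cdot)\to\bar a$, and
$a\nabla u_\xi\rightharpoonup\bar a\xi$. The div--curl lemma now yields
\begin{equation}\label{eq:strong}
a|\nabla u_\xi-\nabla u_{\xi,\ell}|^2\rightharpoonup
(\bar a_\ell-\bar a)|\xi|^2\qquad\text{as measures}.
\end{equation}

\subsection{The effective source}

Fix $i\in\{0,1\}$ and set
\[
G=\sum_{y\in\mathcal B:\,\omega_y=i}g_y,\qquad
\psi_y=1_{\{\omega_y=i\}}\int_{Q_y}g_y\cdot\nabla u_\xi .
\]
The quantity $\psi_y$ is a bounded bilinear form in the restrictions of
$\nabla u$ and $\nabla u_\xi$ to $Q_y$. Replace $u$ and $u_\xi$ by
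$u_{e_1,\ell}$ and $u_{\xi,\ell}$. By \eqref{eq:strong}, this changes the
spatial averages of $\psi_y$ by $O((\bar a_\ell-\bar a)^{1/2})$ in the limit.
After the replacement, the sum of $\psi_y$ over a cube of the partition is a
continuous function of $\omega$, so \eqref{eq:typ} applies.

Letting $\ell\to\infty$, we see that the averages of $\psi_y$ over $rU$
converge to a constant, which is the same for all typical sequences. Almost
every fixed $\omega$ gives a typical sequence, so by the ergodic theorem the
constant is $\E\psi_0$. Therefore, as measures,
\begin{equation}\label{eq:source}
G\cdot\nabla u_\xi\rightharpoonup(\bar g\cdot\xi)1_{B_1(3e_1)},
\qquad\text{where }\bar g\cdot\xi=\E\psi_0 .
\end{equation}

Reflections in the coordinates $x_2,\dots,x_d$ show that $\bar g$ is parallel
to $e_1$. Let a superscript $[k]$ mean that $\omega_0$ is set to $k$. By
\eqref{eq:gy}, $\bar g=-(1-p)\sigma e_1$ for $i=0$ and $\bar g=p\sigma e_1$
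for $i=1$, with the \emph{same} constant
\[
\sigma=(K-1)\,\E\int_{Q_0}\nabla u^{[1]}\cdot\nabla u^{[0]} .
\]
(This expression is familiar as the derivative of $\bar a$ in $p$; compare
\cite{Mo}.) Test the equation of $w=u^{[1]}-u^{[0]}$ with $w$. This gives
\[
\sigma=(K-1)\,\E\int_{Q_0}|\nabla u^{[1]}|^2+\E\int a^{[0]}|\nabla w|^2 .
\]
If $\sigma$ were zero, then $\nabla u$ would vanish on $Q_0$ almost surely,
contradicting $\E\int_{Q_0}\nabla u=e_1$. We define
\[
c_0=\frac{(d-1)\sigma}{d\,3^d\,\bar a}>0 .
\]

\subsection{Proof of \eqref{eq:mean}}

Let $W=w_G$. By \eqref{eq:gy}, $J_z(W)$ is the sum in \eqref{eq:mean} that
corresponds to $i$. After rescaling, $G$ and $\nabla W$ are bounded in
$L^2(\R^d)$. Along a subsequence, $\nabla W\rightharpoonup\nabla\overline W$,
and the divergence free field $q=a\nabla W-G$ converges weakly to some
$\bar q$. Apply the div--curl lemma and \eqref{eq:source} to the identity
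\[
q\cdot\nabla u_\xi=a\nabla u_\xi\cdot\nabla W-G\cdot\nabla u_\xi .
\]
We find $\bar q=\bar a\nabla\overline W-\bar g1_{B_1(3e_1)}$. Thus
$\overline W$ is the finite energy solution of
$\bar a\Delta\overline W=\nabla\cdot(\bar g1_{B_1(3e_1)})$. Outside the ball,
up to a constant,
\[
\overline W(x)=\frac{\bar g\cdot(x-3e_1)}{d\,\bar a\,|x-3e_1|^d}.
\]
Hence $\xi_0:=\nabla\overline W(0)$ equals $(1-p)c_0e_1$ for $i=0$ and
$-pc_0e_1$ for $i=1$.

The function $f=W-u_{\xi_0}$ is $a$-harmonic in $B_r$. Modulo constants,
$f(r\,\cdot)/r$ converges in $L^2(B_1)$ to
$\overline W-\overline W(0)-\xi_0\cdot x=O(|x|^2)$. By Caccioppoli's
inequality, $\limsup\|\nabla f\|_{z,\eta r}\le C\eta$ for each small
$\eta>0$. Since $r_*(z)\ll r$, \eqref{eq:JV} gives $J_z(f)=o(V(r_*(z)))$.
Finally, $J_z(u_{\xi_0})$ equals $(1-p)c_0J_z$ for $i=0$ and $-pc_0J_z$ for
$i=1$. This proves \eqref{eq:mean}.\qed

\section{Appendix: proof of Lemma \ref{lem:LD}}

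The proof uses the subadditivity of $\mathcal D$ and $\mathcal N$, as in
\cite{DM,AS}. For a symmetric matrix $1\le m\le K$, say that a field $b'$ is
\emph{$(m,\eps)$-good} on a square $\square$ if, for all unit vectors $\xi$,
\[
\mathcal D(b',\square,\xi)<\xi\cdot m\xi+\eps,\qquad
\mathcal N(b',\square,\xi)<\xi\cdot m^{-1}\xi+\eps .
\]
This condition is open for H-convergence. Suppose that disjoint
$(m,\eps)$-good squares fill all but a fraction $\tau$ of a larger square.
Glue their minimizers, extended by $\xi\cdot x$ and by $\xi$ respectively.
This shows that the larger square is $(m,\eps+K\tau)$-good.

\emph{Step 1: finitely many conditions suffice.} Let $m_\square$ be the mean
of $b$ on $\square$. By Lebesgue differentiation there are $\eps_k\to0$ and
finite families $\mathcal F_k$ of squares in $U$, with disjoint closures and
diameters tending to $0$, that cover all but $o(1)$ of the area and on each
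of which $b$ is $(m_\square,\eps_k)$-good. Here the test fields
$\xi\cdot x$ and $\xi$ suffice.

Suppose that $b_k$ is $(m_\square,3\eps_k)$-good on every
$\square\in\mathcal F_k$. The glued minimizers converge weakly to
$\xi\cdot x$ and to $\xi$. By \eqref{eq:lsc}, each limit point $b'$ of
$(b_k)$ satisfies $b'\le b$ and $(b')^{-1}\le b^{-1}$. So $b_k\to b$.

Given a neighborhood $O$ of $b$, we can therefore fix $k$ such that every
field that is $(m_\square,3\eps_k)$-good on all $\square\in\mathcal F_k$ lies
in $O$. Let $O'$ be the set of fields that are $(m_\square,\eps_k)$-good on
all these squares. It is a neighborhood of $b$.

\emph{Step 2: tiling.} Let $P_\square(r,\eps)$ be the probability that $a$ is
$(m_\square,\eps)$-good on $r\square$. The square $r_0\square$ lies in a
square made of cells whose side is longer by at most $2$. For large $r_0$,
goodness with $\eps_k$ on the first implies goodness with $2\eps_k$ on the
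second. For $r\gg r_0$, all but a negligible part of $r\square$ is tiled by at
most $(r/r_0)^2$ lattice translates of the second square, and these are
independent. Hence, for all large $r_0$,
\[
\liminf_{r\to\infty}r^{-2}\log P_\square(r,3\eps_k)
\ge r_0^{-2}\log P_\square(r_0,\eps_k).
\]
For large $r$ the squares $r\square$, $\square\in\mathcal F_k$, meet disjoint
sets of cells. Summing over $\square$ gives
\[
\liminf_{r\to\infty}r^{-2}\log\P\{a(r\,\cdot)\in O\}
\ge\limsup_{r\to\infty}r^{-2}\log\P\{a(r\,\cdot)\in O'\}.
\]
So the second supremum in the lemma is at most the first. The reverse
inequality is immediate.\qed

\end{document}
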